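\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{conj}{Conjecture}
\newtheorem*{problem}{Problem $\star$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Pot}{\mathcal{W}}
\newcommand{\hh}{\mathfrak{h}}

\title[Non-planar monotone fronts]{Non-planar monotone fronts for nonlocal, higher order and non-variational phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We consider isotropic, order-preserving, bistable equations of the form $u=K*g(u)$, where $K$ is a radial kernel with finite moments and $u$ may be vector valued. We prove that if such an equation has a planar standing front, then in every dimension $n\geq 9$ it has a strictly monotone solution that joins the two stable states and has no flat level set. Neither an energy nor a symmetry between the states is required. This gives counterexamples of De Giorgi type for convolution models, for isotropic L\'evy operators with finite moments, and for the Gross--Pitaevskii and Lotka--Volterra systems. It also gives one for the fourth order Allen--Cahn equation, as Bonheure and Hamel expected. In addition, we construct non-affine entire graphs of zero nonlocal mean curvature for smooth radial kernels such as the Gaussian. The solutions are trapped between barriers built around the minimal graph of Bombieri, De Giorgi and Giusti.
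\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The subject of this paper is the system
\begin{equation}\label{EQ}
 u_i=K_i*g_i(u)\quad\text{in }\R^n,\qquad i=1,\dots,m,
\end{equation}
which we abbreviate to $u=K*g(u)$. Inequalities between vectors or matrices are understood entry by entry, and a strict inequality is strict in every entry. We fix two states $u_-<u_+$ in $\R^m$, let $Q=\{u_-\leq u\leq u_+\}$, and assume the following.
\begin{itemize}
\item[(H1)] Each $K_i\in L^1(\R^n)$ is a radial probability density with finite moments of all orders.
\item[(H2)] The map $g:\R^m\to\R^m$ is smooth. The matrix $Dg$ is non-negative with positive diagonal in $Q$, and irreducible in the interior of $Q$.
\item[(H3)] $g(u_\pm)=u_\pm$, and $Dg(u_\pm)$ have spectral radius less than $1$.
\item[(H4)] There is a non-decreasing $U:\R\to Q$ with $U(\pm\infty)=u_\pm$ such that $U(x_n)$ solves \eqref{EQ}.
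\end{itemize}
Thus the equation is isotropic, order-preserving and bistable, and its two phases can coexist across a plane. Many differential and integro-differential equations take this form once their linear part is inverted. We ask whether the phases can also coexist across a curved graph.

\begin{problem}
Let $n\geq 9$. Does \eqref{EQ} always have a solution that increases from $u_-$ to $u_+$ in the variable $x_n$ and whose level sets are not flat?
\end{problem}

The question goes back to the Allen--Cahn equation, which is \eqref{EQ} with $m=1$ and $K$ a resolvent kernel of the Laplacian.

\begin{conj}[De Giorgi \cite{DG}]
For $n\leq 8$, a bounded entire solution of $-\Delta u=u-u^3$ with $\del_{x_n}u>0$ has hyperplanes as its level sets.
\end{conj}

The conjecture was proved by Ghoussoub and Gui \cite{GG} for $n=2$ and by Ambrosio and Cabr\'e \cite{AC} for $n=3$. Savin \cite{Savin} proved it for $n\leq8$ when $u\to\pm1$ as $x_n\to\pm\infty$, and a proof without this condition is given in the recent preprint \cite{OAI}. The restriction on the dimension reflects the non-affine entire minimal graph $\Gamma\subset\R^9$ of Bombieri, De Giorgi and Giusti \cite{BdGG}. Del Pino, Kowalczyk and Wei \cite{PKW} showed that it is necessary by placing a transition layer along a large dilation of $\Gamma$. A variational construction follows from \cite{JM, LWW}. Non-planar examples have since been found for a free boundary problem \cite{Kam}, for Serrin's overdetermined problem \cite{PPW}, for an anisotropic equation \cite{LWWW}, and for fractional Laplacians of order greater than one \cite{Frac}. Each of these works treats a scalar Euler--Lagrange equation with a homogeneous principal part.

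The same symmetry question has been raised for models that lack this structure. For convolution equations and for operators with compactly supported kernels, one-dimensional symmetry in the plane is proved in \cite{HV, HRSV}. For gradient systems it is studied in low dimensions in \cite{FG}, and for the two-component Gross--Pitaevskii system under uniform limits in \cite{FSS}. Bonheure and Hamel \cite[Conjecture 1.2]{BH} formulated the conjecture for the fourth order Allen--Cahn equation and stated that they expect it to hold only for $n\leq 8$. To our knowledge, the literature contains no counterexample for any of these isotropic equations, apart from cases that reduce to a scalar second order equation. We answer Problem $\star$ for the whole class at once.

\begin{theorem}\label{main}
Assume \emph{(H1)--(H4)} and let $n\geq9$. Then \eqref{EQ} has a smooth solution $u:\R^n\to Q$ with
\[
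 \del_{x_n}u>0,\qquad \lim_{x_n\to\pm\infty}u(x',x_n)=u_\pm,
\]
such that no level set of any component of $u$ is a hyperplane.

More precisely, let $n=9$. After a suitable translation of $U$, there is such a solution for every small $\eps>0$, and it satisfies
\begin{equation}\label{close}
 |u(x)-U(d(x))|\leq C\eps^{1/2}(1+\eps|x'|)^{-5/8},
\end{equation}
where $d$ is the signed distance to $\eps^{-1}\Gamma$.
\end{theorem}

In the next statement $\Pot$ is any smooth function, not necessarily even, with $\Pot(\pm1)=\Pot'(\pm1)=0<\Pot''(\pm1)$ and $\Pot>0$ in $(-1,1)$.

\begin{coro}\label{models}
Let $n\geq 9$. Each of the following equations has a smooth solution that is strictly monotone in $x_n$, joins the two stable states, and has no flat level set.
\begin{itemize}
\item[(a)] The equation
\[
 a\Delta u+\int\big(u(x+\xi)+u(x-\xi)-2u(x)\big)N(\xi)\,d\xi=\Pot'(u),
\]
where $a\geq0$, $N\geq0$ is radial, $\int|\xi|^jN<\infty$ for all $j\geq2$, and $a>0$ or $\int N=\infty$.
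\item[(b)] The convolution model $K*u-u=\Pot'(u)$ of \cite{BFRW}, where $K$ satisfies \emph{(H1)} and $1+\Pot''>0$ on $[-1,1]$. After rescaling $u$, this includes the mean field equation $u=\tanh(\beta K*u)$ with $\beta>1$.
\item[(c)] The fourth order equation $\Delta^2u-\beta\Delta u=u-u^3$, for every $\beta\geq\sqrt8$.
\item[(d)] The Gross--Pitaevskii system
\[
 \Delta u=u(u^2+\gamma v^2-1),\qquad \Delta v=v(v^2+\gamma u^2-1),\qquad\gamma>1.
\]
\item[(e)] The Lotka--Volterra system
\[
 \Delta u+u(1-u-av)=0,\qquad D\Delta v+v(1-v-bu)=0,
\]
with $a,b>1$ and $D>0$, whenever its monotone travelling front has speed zero, for instance when $D=1$ and $a=b$.
\end{itemize}
\end{coro}

Part (c) covers the full range of $\beta$ in the conjecture of Bonheure and Hamel.

The discontinuous choice $g=\operatorname{sgn}$ leads to a Bernstein problem for the nonlocal mean curvature with an integrable kernel, in the sense of \cite{MRT}. Non-affine entire graphs were recently constructed for the fractional perimeter by del Pino and Wei \cite{PW}. We obtain them for smooth kernels.

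\begin{theorem}\label{bernstein}
Let $n\geq9$ and let $K\geq0$ be a radial Schwartz function on $\R^n$ with $K(0)>0$. There is a smooth non-affine function on $\R^{n-1}$ whose epigraph $E$ satisfies
\[
 \int_{\R^n}\big(1_E-1_{E^c}\big)(y)\,K(x-y)\,dy=0\qquad\text{for all }x\in\del E.
\]
\end{theorem}

We make no claim about dimensions $n\leq8$, or about kernels with algebraic tails.

The proofs use barriers whose interfaces are displaced from $\eps^{-1}\Gamma$ by a positive supersolution of the Jacobi operator. This technique is due to Kamburov \cite{Kam}, who applied it to a free boundary problem, and supersolutions with the same two-term structure as ours appear in \cite{PKW, Kam}. Curvature terms caused by an asymmetric profile also occur in \cite{PPW}. Correctors for curved nonlocal fronts are familiar from the derivation of mean curvature flow in \cite{DOPT, KS}, and our treatment of the region far from the interface follows Fife and McLeod \cite{FM}.

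\section{Outline of the argument.}

Suppose that we place the profile $U$ along a minimal hypersurface whose curvature is of size $\ell^{-1}\ll1$, and displace it in the normal direction by a small function $h$. The error in \eqref{EQ} then has the form
\begin{equation}\label{formal}
 -(\J h)\,\Xi+E_2+E_3+E_4+\text{smaller terms}.
\end{equation}
Here $\J=\Delta+|A|^2$ is the Jacobi operator, $\Xi$ is a fixed positive function of the normal variable, and $E_k$ is a curvature term of size $\ell^{-k}$. To obtain an ordered pair of barriers, we need a positive $h$ for which $-\J h$ dominates the other terms. On the Simons cone in $\R^8$,
\[
 \J r^{-p}=(p-2)(p-3)\,r^{-p-2},
\]
so near the cone we can only hope to dominate errors that decay faster than $r^{-4}$. None of $E_2,E_3,E_4$ is small enough on grounds of size alone, and each is handled differently.
\begin{itemize}
\item The term $E_2$ is $|A|^2$ times a function of the normal variable. A corrector reduces it to a multiple of $|A|^2\Xi$, and a constant displacement removes this multiple because $\J1=|A|^2$.
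\item The term $E_3$ changes sign with the orientation, so it vanishes on the Simons cone. On $\Gamma$ it therefore carries an extra factor $\vartheta$ that measures the distance to the cone.
\item The term $E_4$ equals $\ell^{-4}$ times a function of the normal variable, up to an error with the same factor $\vartheta$. It is removed by a second corrector and a displacement of the form $r^{-2}\log r$.
\end{itemize}
We never compute $E_3$ and $E_4$. Only their homogeneity and invariance matter, which is why one proof covers all the models.

Section \ref{geometry} contains the geometry, including a positive supersolution of $\J$ that absorbs $\vartheta r^{-3}$. It uses the original bounds of \cite{BdGG} and a Liouville theorem from \cite{ES}, and needs no refined asymptotics of $\Gamma$. Section \ref{front} gives the linear theory of the planar front. The barriers are built in Section \ref{barriers}. In Section \ref{solution} monotone iteration produces the solution, so no energy is needed. Corollary \ref{models} is verified in Appendix \ref{appendix}.

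\section{The minimal graph $\Gamma$ and its Jacobi operator.}\label{geometry}

\subsection{Notation and statements.}
For $X=(X',X_9)\in\R^8\times\R$ we write
\[
 r=|X'|,\qquad q=X_1^2+\dots+X_4^2-X_5^2-\dots-X_8^2,
\]
and we let $\Cyl=\{q=0\}\subset\R^9$ be the cylinder over the Simons cone. Besides the standard compactness and regularity theory of minimizing boundaries \cite{Giusti}, we use three known facts.
\begin{itemize}
\item[(F1)] \cite[Section IV]{BdGG} The minimal surface equation on $\R^8$ has a smooth $O(4)\times O(4)$-invariant solution $F$ with
\begin{equation}\label{bdgg}
 qF\geq0,\qquad r|q|\leq|F|\leq C(1+r^3).
\end{equation}
\item[(F2)] \cite{BdGG, HS} The Simons cone is strictly stable and strictly minimizing. Each of its two sides is foliated by the dilates of a smooth minimal hypersurface that meets every ray in that side once and transversally. We call these hypersurfaces \emph{leaves}.
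\item[(F3)] \cite[Theorem 1.1]{ES} If a smooth complete embedded minimal hypersurface of $\R^9$ lies on one side of $\Cyl$, and its density at infinity is less than twice that of $\Cyl$, then it is $S\times\R$ for a leaf $S$.
\end{itemize}
Let $\Gamma$ be the graph of $F$, with upward normal $\nu$, second fundamental form $A$ and Jacobi operator $\J=\Delta_\Gamma+|A|^2$. Since $\nu_9>0$ and $\J\nu_9=0$, the operator $\J$ obeys the maximum principle on bounded domains.

We define the following weights on $\R^9$:
\[
 \rho=(1+r^2)^{1/2},\quad \langle X\rangle=(1+|X|^2)^{1/2},\quad
 \vartheta=\frac{\langle X\rangle}{\rho^3+\langle X\rangle},\quad \mu=\vartheta^{3/4}\rho^{-21/8}.
\]
They satisfy
\begin{gather}
 \tfrac12\rho^{-2}\leq\vartheta\leq1,\qquad \vartheta\rho^{-3}\leq\rho^{-3/8}\mu,\qquad \mu\geq\tfrac12\rho^{-33/8},\label{weights}\\
 |D^j\mu|\leq C_j\rho^{-j}\mu,\qquad \mu(X+Y)\leq(1+|Y|)^6\mu(X).\label{moderate}
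\end{gather}
On $\Gamma$, the weight $\vartheta$ is comparable to $\langle X\rangle\rho^{-3}$ by \eqref{bdgg}.

The first lemma describes $\Gamma$ at its natural scale; compare \cite{Simon}.

\begin{lemma}\label{limits}
Let $X^j\in\Gamma$ and $r_j=r(X^j)\to\infty$. A subsequence of $r_j^{-1}(\Gamma-X^j_9e_9)$ converges in $\{r>0\}$, smoothly and with multiplicity one, either to $\Cyl$ or to $S\times\R$ for a leaf $S$. If $\vartheta(X^j)\to0$, the limit is $\Cyl$.
\end{lemma}

By compactness it follows that, in a ball of radius $c\rho(X)$ about any $X\in\Gamma$, the hypersurface $\Gamma$ is the graph over its tangent plane of a function $G$ with
\begin{equation}\label{localgraph}
 G(0)=0,\qquad DG(0)=0,\qquad |D^jG|\leq C_j\rho(X)^{1-j}.
\end{equation}
Hence the signed distance to $\Gamma$ and the nearest point projection are smooth within distance $c'\rho$ of $\Gamma$, and their derivatives of order $j\geq1$ are $O(\rho^{1-j})$ there. The Harnack and Schauder estimates for $\J$ hold at scale $\rho$ with uniform constants.

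A \emph{curvature polynomial of weight $k$} is an $O(8)$-invariant polynomial in the tensors $D^jG(0)$, $j\geq2$, that is homogeneous of degree $k$ when $D^jG(0)$ is given degree $j-1$. These polynomials form a finite-dimensional space, on which we fix a norm. Each of them defines a function on any oriented hypersurface.

\begin{lemma}\label{cone}
There is a linear functional $P\mapsto\overline P$ on the curvature polynomials of weight $k$ such that
\[
 |P-\overline P\rho^{-k}|\leq C_k\|P\|\,\vartheta\rho^{-k}\quad\text{on }\Gamma.
\]
For $k=3$ this functional is zero. Moreover,
\begin{equation}\label{logterm}
 \J(\rho^{-2}\log\rho)=\rho^{-4}+O(\vartheta\rho^{-4}\log2\rho)\quad\text{on }\Gamma.
\end{equation}
\end{lemma}

Homogeneous supersolutions on the leaves are known from \cite{HS, Sz}. For the Simons cone, plain powers suffice.

\begin{lemma}\label{powers}
For $2<p<3$ there is $c>0$ such that $\J\rho^{-p}\leq-c\rho^{-p-2}$ outside a compact subset of $\Gamma$.
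\end{lemma}

\begin{prop}\label{omega}
There is a smooth function $\omega>0$ on $\Gamma$ with
\[
 \J\omega=-\mu,\qquad |\nabla^j\omega|\leq C_j\rho^{2-j}\mu\quad(j\geq0).
\]
\end{prop}

\subsection{Proofs.}

\begin{proof}[Proof of Lemma \ref{limits}]
The rescaled graphs are minimizing boundaries, so a subsequence converges to a non-empty $O(4)\times O(4)$-invariant minimizing boundary $\Sigma$. Its singular set is invariant and has dimension at most $1$, while every orbit in $\{r>0\}$ has dimension at least $3$. Thus $\Sigma$ is smooth in $\{r>0\}$, and the convergence there is smooth with multiplicity one.

By \eqref{bdgg} we may assume that $X^j_9/r_j^3\to t\in\R$, and then
\[
 tq\geq0,\qquad r|q|\leq|t|\leq Cr^3\qquad\text{on }\Sigma.
\]
If $t=0$, which is the case when $\vartheta(X^j)\to0$, the boundary $\Sigma$ is contained in $\Cyl$ and hence equals $\Cyl$. If $t\neq0$, then $\Sigma$ avoids $\{r=0\}$, so it is smooth, and it lies on one side of $\Cyl$. Its tangent cones at infinity are minimizing boundaries contained in $\Cyl$, so its density at infinity is that of $\Cyl$. Now (F3) applies.
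\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
The isometries of $\Cyl$ include the exchange of the two factors $\R^4$. They act transitively on pairs consisting of a point with a given $r>0$ and a unit normal at that point. Therefore $P=\overline Pr^{-k}$ on $\Cyl$, with the same constant $\overline P$ for both orientations. The monomials of weight $3$ are of the types $D^4G$, $D^2G\,D^3G$ and $(D^2G)^3$. The second type is excluded by invariance under $-I\in O(8)$. So for $k=3$ the polynomial $P$ is odd in $G$, and $\overline P=0$.

On functions of $r$, the Jacobi operator of $\Cyl$ is $\del_r^2+6r^{-1}\del_r+6r^{-2}$. It maps $r^{-2}\log r$ to $r^{-4}$.

Let $\vartheta_0>0$ be small. Where $\vartheta\geq\vartheta_0$, both estimates follow from \eqref{localgraph}. Suppose that $X\in\Gamma$ and $\vartheta(X)<\vartheta_0$. Then $\rho(X)$ is large by \eqref{weights}. By Lemma \ref{limits}, in $B_{\rho(X)/2}(X)$ the hypersurface $\Gamma$ is the normal graph over $\Cyl$ of a function $\varphi$ that is small in the scale-invariant $C^2$ norm. For $Y\in\Gamma$ in this ball, \eqref{bdgg} gives
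\[
 \operatorname{dist}(Y,\Cyl)\leq|q|/r\leq|Y_9|/r^2\leq C\vartheta\rho.
\]
Both hypersurfaces are minimal, so $\varphi$ solves a homogeneous linear elliptic equation whose rescaled coefficients are bounded with all their derivatives. Hence $\rho^{j-1}|\nabla^j\varphi|\leq C_j\vartheta$ in the concentric ball of half the radius. After rescaling to unit size, the curvature polynomials and the coefficients of the Jacobi operators of $\Gamma$ and $\Cyl$ thus differ by $O(\vartheta)$. Since also $\rho/r=1+O(\vartheta)$, together with its scaled derivatives, both estimates follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{powers}]
By Lemma \ref{limits}, it is enough to prove
\begin{equation}\label{leafineq}
 r^{p+2}(\Delta_S+|A_S|^2)r^{-p}\leq(p-2)(p-3)
\end{equation}
when $S$ is the Simons cone or a leaf. On the cone this is an equality.

Let $S$ be an invariant leaf, say in $\{q>0\}$. Write the lengths of the two $\R^4$-components of $X'$ as $r\cos\theta$ and $r\sin\theta$. Then $S$ is generated by a smooth curve $r=r(\theta)$, $0\leq\theta<\pi/4$, with $r'(0)=0$. Define $\beta\in(0,\pi)$ and $\gamma$ by
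\[
 \cot\beta=r'/r,\qquad\gamma=\cot2\theta\cot\beta.
\]
The principal curvatures of $S$, multiplied by $r$, are $(1+\beta')\sin\beta$, together with $a$ and $-b$, each three times, where
\[
 a=\frac{\sin(\theta+\beta)}{\cos\theta},\qquad b=\frac{\cos(\theta+\beta)}{\sin\theta}.
\]
We have $a-b=2(1-\gamma)\sin\beta$ and $ab=1-2(1-\gamma)\sin^2\beta$. Minimality therefore reads $\beta'=6\gamma-7$, and
\[
 r^2|A_S|^2=6ab+12(a-b)^2=6+12(1-\gamma)(3-4\gamma)\sin^2\beta.
\]
As $\gamma(0^+)=-\beta'(0)/2$, we get $\gamma(0^+)=7/8$. Differentiation gives
\[
 \gamma'=(2\gamma-1)(2-3\gamma)\cot\beta+(7-8\gamma)\cot2\theta,
\]
which is positive when $\gamma=2/3$ and negative when $\gamma=1$. So $2/3<\gamma<1$ along the whole curve, and $r^2|A_S|^2\leq6+\frac43\sin^2\beta$.

Finally, $\Delta_Sr^2=14$ and $|\nabla_Sr|^2=\cos^2\beta$, so that
\[
 r^{p+2}\Delta_Sr^{-p}=p^2-5p-p(p+2)\sin^2\beta.
\]
Since $p(p+2)>4/3$, we obtain \eqref{leafineq}.
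\end{proof}

\begin{proof}[Proof of Proposition \ref{omega}]
Because $\Gamma$ is minimal and $\langle X\rangle\geq\rho$, the product rule gives
\[
 \J\big(\langle X\rangle^{3/4}\rho^{-23/8}\big)\leq\langle X\rangle^{3/4}\J\rho^{-23/8}+C\rho^{-33/8}.
\]
By Lemma \ref{powers} we can choose $C_1$, $C_2$ and $R_0$ so that the function
\[
 \omega_0=C_1\langle X\rangle^{3/4}\rho^{-23/8}+C_2\rho^{-17/8}
\]
satisfies $\J\omega_0\leq-\mu$ for $r\geq R_0$, and so that $\J\rho^{-5/2}\leq0$ there. Note that $\omega_0+\rho^{-5/2}\leq C\rho^2\mu$ on $\Gamma$.

For $R>R_0$, let $\omega_R$ solve $\J\omega_R=-\mu$ in $\Gamma\cap\{r<R\}$ with zero boundary values. These functions are positive and increase with $R$. Put $M_R=\max_{r\leq R_0}\omega_R/\nu_9$. The maximum principle in $\{R_0<r<R\}$ yields
\begin{equation}\label{twobounds}
 \omega_R\leq M_R\nu_9+\omega_0,\qquad\omega_R\leq CM_R\rho^{-5/2}+\omega_0.
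\end{equation}

Suppose that $M_R\to\infty$. Then a subsequence of $\omega_R/M_R$ converges to a Jacobi field $\phi\leq C\rho^{-5/2}$ that satisfies $\phi\leq\nu_9$, with equality at some point. By the strong maximum principle $\phi=\nu_9$, so $|\nabla F|\geq c\rho^{5/2}$ for large $\rho$. On the other hand, \eqref{bdgg} shows that $F-\delta\rho^{7/2}$ attains its maximum for each $\delta>0$. The maximum points tend to infinity as $\delta\to0$, because $\sup F=\infty$. At these points $|\nabla F|\leq\frac72\delta\rho^{5/2}$, which is a contradiction.

Hence $M_R$ is bounded, and by \eqref{twobounds} the functions $\omega_R$ increase to a solution $\omega\leq C\rho^2\mu$. The derivative bounds follow from \eqref{moderate} and the Schauder estimates at scale $\rho$.
\end{proof}

\section{The planar front and its linearization.}\label{front}

From now on $n=9$. This loses nothing: for $n>9$ we look for solutions that depend only on the last nine variables, and integrating $K$ over the other variables preserves our hypotheses. We regard functions of one variable as functions of $x_9$. On them $K$ acts by convolution with its one-dimensional marginal
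\[
 k(z)=|S^7|\int_{|z|}^\infty K(t)\,(t^2-z^2)^3\,t\,dt,
\]
which is positive near $z=0$.

\begin{lemma}\label{regular}
A bounded measurable solution of \eqref{EQ} is smooth with bounded derivatives of all orders. The same is true for a bounded solution of $\psi=K*(B\psi)+f$, if $B$ and $f$ are bounded with all their derivatives. If a solution $u:\R^9\to Q$ of \eqref{EQ} is non-decreasing in $x_9$ with limits $u_\pm$, then $\del_9u>0$.
\end{lemma}

\begin{proof}
Write $K=K'+K''$ with $K'\in C_c^\infty$ and $\|K''\|_{L^1}$ small. Every difference quotient $v$ of the solution then satisfies $\|v\|_\infty\leq C+\frac12\|v\|_\infty$, so the solution is Lipschitz. Only the Lipschitz continuity of $g$, or of $B$ and $f$, has been used. The argument can therefore be repeated for the differentiated equations.

For the last assertion, (H2) gives $\del_9u_i\geq c\,K_i*\del_9u_i$. So the zero set of $\del_9u_i$ is invariant under translation by any point of $\operatorname{supp}K_i$. This support contains a sphere, which generates $\R^9$ under addition. Since $\del_9u_i\not\equiv0$, the zero set is empty.
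\end{proof}

In particular $U'>0$, and $U$ takes its values in the interior of $Q$.

By (H3) and Perron's theorem there are matrices $B_\pm>Dg(u_\pm)$, vectors $p_\pm$ with all entries at least $1$, and numbers $\sigma,\sigma_1>0$ such that
\begin{equation}\label{perron}
 B_\pm p_\pm\leq(1-2\sigma)p_\pm,\qquad -B_\pm\leq Dg(v)\leq B_\pm\quad\text{for }|v-u_\pm|\leq\sigma_1.
\end{equation}
Let $\sigma_2=\sigma/(2\max|p_\pm|)$. Fix $M$ so that $\int_{|\xi|>M}K_i\leq\sigma_2$ for all $i$, and $|U(z)-u_\pm|\leq\sigma_1/2$ for $\pm z\geq M$. We call a continuous function $\eta>0$ \emph{slowly varying} if
\[
 \eta(x+\xi)\leq(1+\kappa|\xi|)^j\eta(x),\qquad\int\big((1+\kappa|\xi|)^j-1\big)K_i\,d\xi\leq\sigma_2
\]
for some $j,\kappa\geq 0$ and all $i$. For each $j$, the second condition holds when $\kappa$ is small.

Given a $1$-Lipschitz function $d$, let $(B_d,p_d)$ equal $(B_+,p_+)$ where $d\geq0$ and $(B_-,p_-)$ where $d<0$. If $|d(x)|>M$, then $d$ has constant sign in the ball of radius $M$ about $x$. Hence a slowly varying $\eta$ satisfies
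\begin{equation}\label{contract}
 K*(\eta B_dp_d)\leq(1-\sigma)\,\eta p_d\quad\text{in }\{|d|>M\},\qquad K_i*\eta\leq2\eta\quad\text{in }\R^9.
\end{equation}
This gives a maximum principle away from the interface.

\begin{lemma}\label{tails}
Let $\eta$ be slowly varying and $a\geq0$. Suppose that $\varphi\geq0$ is bounded and measurable, vanishes in $\{|d|\leq M\}$, and satisfies $\varphi\leq K*(B_d\varphi)+a\eta p_d$. Then $\varphi\leq\sigma^{-1}a\,\eta p_d$.
\end{lemma}

\begin{proof}
Let $\mathcal T\varphi=1_{\{|d|>M\}}K*(B_d\varphi)$ and iterate the inequality $\varphi\leq\mathcal T\varphi+a\eta p_d$. By \eqref{contract} we have $\mathcal T^j(\eta p_d)\leq(1-\sigma)^j\eta p_d$. The same estimate with the constant weight shows that $\mathcal T^j\varphi\to0$.
\end{proof}

We now set
\[
 Z=g(U),\qquad B=Dg(U),\qquad\Lin\psi=k*(B\psi)-\psi,
\]
and
\[
 \Xi(s)=\frac12\int K(\xi)\,\xi_1^2\,Z'(s+\xi_9)\,d\xi.
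\]
Since $Z'=BU'>0$, we have $\Xi>0$. Let $\mathcal S$ be the Schwartz space of functions $\R\to\R^m$.

\begin{lemma}\label{fredholm}
The functions $U'$ and $\Xi$ belong to $\mathcal S$. For every $f\in\mathcal S$ there are $\psi\in\mathcal S$ and $c\in\R$ with $\Lin\psi+f=c\,\Xi$.
\end{lemma}

\begin{proof}
We first show that a bounded $\psi$ with $\Lin\psi\in\mathcal S$ belongs to $\mathcal S$. Take $d=z$, and let $\varphi$ have the components $|\psi_i|1_{\{|z|>M\}}$. Then $\varphi-k*(B_d\varphi)$ is bounded above by $|\Lin\psi|+Ck*1_{[-M,M]}$, which decays faster than any power. Lemma \ref{tails} with $\eta=(1+\kappa|z|)^{-j}$ gives the same decay for $\psi$. Its derivatives are bounded by Lemma \ref{regular}, and they decay by interpolation. As $\Lin U'=0$, we get $U'\in\mathcal S$, and then $\Xi\in\mathcal S$.

On the space of bounded continuous functions, the operator $\psi\mapsto k*(1_{\{|z|>M\}}B\psi)$ has spectral radius less than $1$ by \eqref{contract}. The operator $\psi\mapsto k*(1_{\{|z|\leq M\}}B\psi)$ is compact. So $\Lin$ is Fredholm of index zero.

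Suppose that $\psi$ is bounded and continuous and $\Lin\psi\geq0$. Let $t$ be the least number for which $\phi=\psi-tU'\leq0$ on $[-M,M]$. Then $\phi^+\leq k*(B_d\phi^+)$, so $\phi\leq0$ everywhere by Lemma \ref{tails}. Some component $\phi_i$ has a zero. Near any of its zeros, the inequality $\phi_i\leq k_i*\sum_jB_{ij}\phi_j$ forces $B_{ij}\phi_j=0$ for all $j$. Since $B_{ii}>0$, this gives $\phi_i\equiv0$, and irreducibility then gives $\phi\equiv0$.

Thus the kernel of $\Lin$ is spanned by $U'$, and the positive function $\Xi$ is not in the range. The range has codimension one, and the lemma follows.
\end{proof}

\section{Construction of the barriers.}\label{barriers}

\subsection{The approximate solutions.}
Let $\Gamma_\eps=\eps^{-1}\Gamma$. From here on $d$ is the signed distance to $\Gamma_\eps$, positive above it, $\pi$ is the nearest point projection, and $\nu$, $A$, $\J_\eps$ refer to $\Gamma_\eps$. The functions $\rho,\vartheta,\mu,\omega$ are always evaluated at $\eps x$. Constants do not depend on $\eps$, and $o(\cdot)$ refers to $\eps\to0$, uniformly in $x$. We put
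\[
 \ell=\rho/\eps,\qquad\eta=\eps^{5/2}\mu,\qquad Tw=K*g(w).
\]
By \eqref{moderate}, $\eta$ is slowly varying for small $\eps$.

Let $c_4\in\R$ and $\psi_2,\psi_4\in\mathcal S$; they will be chosen below. For $\tau\in\{-1,0,1\}$ we define on $\Gamma_\eps$
\begin{align*}
 h_\tau&=c_4\,\ell^{-2}\log\rho+\tau\eps^{1/2}\omega,\\
 \Phi(y,s)&=U(s)+|A|^2(y)\,\psi_2(s)+\ell(y)^{-4}\psi_4(s).
\end{align*}
The approximate solutions are
\[
 w_\tau=\Phi(\pi,\,d-h_\tau\circ\pi)\quad\text{in }\{|d|<\ell^{1/2}\},\qquad w_\tau=U(d)\quad\text{elsewhere}.
\]
They need not be continuous, which is harmless for an integral equation.

By Proposition \ref{omega} we have $\ell^j|\nabla^jh_\tau|\leq C_j\hh$, where
\[
 \hh=\ell^{-2}\log2\rho+\ell^2\eta\leq C\eps^{1/2}\rho^{-5/8}\leq C\ell^{-1/2}.
\]
In particular
\begin{equation}\label{wclose}
 |w_\tau-U(d)|\leq C\eps^{1/2}\rho^{-5/8}.
\end{equation}
From \eqref{weights} we get $\vartheta\ell^{-3}\leq\ell^{-3/8}\eta$ and $\ell^{-33/8}\leq2\eta$. Since $\ell^{-2}\hh^2\leq C\ell^{-5/2}\hh$, it follows that
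\begin{equation}\label{small}
 \vartheta\ell^{-3}+\ell^{-5}+\ell^{-3}\hh+\ell^{-2}\hh^2\leq C\ell^{-1/3}\eta.
\end{equation}

\begin{prop}\label{expansion}
After a translation of $U$, one can choose $c_4,\psi_2,\psi_4$, independently of $\eps$ and $\tau$, so that
\[
 Tw_\tau-w_\tau=\tau\eta\,\Xi(d)+O(\ell^{-1/4}\eta)\qquad\text{in }\R^9.
\]
\end{prop}

\begin{proof}
Fix $x$ and let $L=\ell(x)^{1/120}$. By \eqref{small}, any term on the left of \eqref{small}, multiplied by $L^{10}$, is an admissible error. By (H1), we may restrict the integrals below to $|\xi|\leq L$, or extend them back to $\R^9$, at a cost that is $O(\ell^{-j})$ for every $j$.

If $\pm d(x)>2L$, then $w_\tau-u_\pm$ is $O(\ell^{-j})$ in $B_L(x)$, and so is $\Xi(d(x))$. The claim follows from $g(u_\pm)=u_\pm$.

Assume now that $z=d(x)$ satisfies $|z|\leq2L$, and let $y=\pi(x)$. We evaluate the weights at $y$; this changes them by factors $1+O(L/\ell)$. Put $\bar h=h_\tau(y)$ and $s=z-\bar h$. Take orthonormal coordinates $t=(t',t_9)$ centered at $y$, with last axis along $\nu(y)$. In them $\Gamma_\eps$ is the graph of a function $G$ with $D^2G(0)=A(y)$, and $x+\xi$ is the point $t=(\xi',\,s+\bar h+\xi_9)$. For $|\xi|\leq L$, Taylor's formula at $t=0$ gives
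\begin{align*}
 d(x+\xi)-\bar h&=s+\xi_9+d_1+d_2+d_3+d_4+O(\ell^{-5}L^6),\\
 |A|^2(\pi(x+\xi))&=|A|^2(y)+a_3+a_4+O(\ell^{-5}L^3).
\end{align*}
Here $d_j$ and $a_j$ are universal polynomials in $t$ and the derivatives of $G$ at $0$. They have weight $j$ in the latter, are unchanged under a simultaneous action of $O(8)$ on $t'$ and $G$, and are $O(\ell^{-j}L^{2j})$. The first two are
\[
 d_1=-\tfrac12A(\xi',\xi'),\qquad d_2=-\tfrac16D^3G(0)(\xi',\xi',\xi')-\tfrac12t_9|A\xi'|^2.
\]

\emph{Step 1: constant displacement.} Consider
\[
 w'=U(d-\bar h)+(|A|^2\circ\pi)\,\psi_2(d-\bar h).
\]
We expand $g(w'(x+\xi))$ up to weight $4$, with remainder $O(\ell^{-5}L^{10})$. The terms of weights $0$, $1$ and $2$ are
\[
 Z,\qquad d_1Z',\qquad d_2Z'+\tfrac12d_1^2Z''+|A|^2B\psi_2,
\]
where the functions of one variable are evaluated at $s+\xi_9$. Now integrate against the radial kernel $K$. Weight $0$ gives $U(s)$. Weight $1$ gives zero, since $\operatorname{tr}A=0$. In weight $2$ the cubic term is odd in $\xi'$, while $|A\xi'|^2$ may be replaced by $|A|^2\xi_1^2$ and $A(\xi',\xi')^2$ by $2|A|^2\xi_1^2\xi_2^2$. Thus
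\begin{equation}\label{step1}
 (Tw'-w')(x)=|A|^2\big(\Lin\psi_2+f_2-(s+\bar h)\Xi\big)(s)+P^3_{s,\bar h}+P^4_{s,\bar h}+O(\ell^{-5}L^{10}),
\end{equation}
where
\[
 f_2(s)=\int K(\xi)\Big(\tfrac14\xi_1^2\xi_2^2\,Z''(s+\xi_9)-\tfrac12\xi_1^2\xi_9\,Z'(s+\xi_9)\Big)d\xi.
\]
The components of $P^j_{s,\bar h}$ are curvature polynomials of weight $j$, evaluated at $y$. Their coefficients are polynomials in $\bar h$ whose own coefficients are Schwartz functions of $s$. Indeed, every term of positive weight contains $\psi_2$, or a derivative of $U$ or $\psi_2$, as a factor, and $K$ has finite moments.

By Lemma \ref{fredholm} we choose $\psi_2$ and $c_2$ with $\Lin\psi_2+f_2-s\,\Xi=c_2\Xi$. Replacing $U$ and $\psi_2$ by $U(\cdot-c_2)$ and $\psi_2(\cdot-c_2)$ translates $\Lin\psi_2$, $f_2$ and $\Xi$ by the same amount. We may therefore assume that $c_2=0$. The first term on the right of \eqref{step1} is then $-|A|^2\bar h\,\Xi(s)$.

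Lemma \ref{cone}, rescaled to $\Gamma_\eps$, gives
\[
 P^3_{s,\bar h}=O(\vartheta\ell^{-3}),\qquad P^4_{s,\bar h}=\ell^{-4}f_4(s)+O\big((\vartheta+\hh)\ell^{-4}\big),
\]
where $f_4(s)=\overline{P^4_{s,0}}$ is a function in $\mathcal S$ that does not depend on $x$, $\eps$ or $\tau$. We choose $\psi_4$ and $c_4$ so that $\Lin\psi_4+f_4=c_4\Xi$. Passing from $w'$ to $w''=\Phi(\pi,d-\bar h)$ adds $\ell^{-4}\Lin\psi_4(s)+O(\ell^{-5}L^2)$ to \eqref{step1}. Hence
\begin{equation}\label{frozen}
 (Tw''-w'')(x)=\big(c_4\ell^{-4}-|A|^2\bar h\big)\,\Xi(s)+O(\ell^{-1/4}\eta).
\end{equation}

\emph{Step 2: variable displacement.} We have $w_\tau(x)=w''(x)$. The increment $\tilde h=h_\tau(\pi(x+\xi))-\bar h$ is $O(\ell^{-1}\hh L)$. More precisely,
\[
 \tilde h=\nabla h_\tau\cdot\xi'+t_9A(\xi',\nabla h_\tau)+\tfrac12\nabla^2h_\tau(\xi',\xi')+O(\ell^{-3}\hh L^3),
\]
with the derivatives taken at $y$. At the point $x+\xi$,
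\[
 g(w_\tau)-g(w'')=-\tilde h\,\big(Z'+d_1Z''+O(\ell^{-2}L^4)\big)+O(\tilde h^2).
\]
The terms containing $\nabla h_\tau$ in the product of the displayed expansions are odd in $\xi'$ and integrate to zero. The Hessian term, multiplied by $Z'$, produces the Laplacian of $h_\tau$. So
\[
 (Tw_\tau-Tw'')(x)=-\Delta_{\Gamma_\eps}h_\tau(y)\,\Xi(s)+O\big(L^5(\ell^{-3}\hh+\ell^{-2}\hh^2)\big).
\]
Adding \eqref{frozen}, we obtain
\[
 (Tw_\tau-w_\tau)(x)=\big(c_4\ell^{-4}-\J_\eps h_\tau\big)(y)\,\Xi(s)+O(\ell^{-1/4}\eta).
\]
By \eqref{logterm} and Proposition \ref{omega}, $\J_\eps h_\tau=c_4\ell^{-4}-\tau\eta+O(\vartheta\ell^{-3})$. Since $\Xi(s)=\Xi(z)+O(\ell^{-1/2})$, the proof is complete.
\end{proof}

\subsection{The subsolution and the supersolution.}
The map $T$ preserves order only among functions with values in $Q$, and it maps that class into itself. The correctors may push $w_\tau$ slightly outside $Q$. Let $\Pi:\R^m\to Q$ be the truncation of each component.

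\begin{lemma}\label{truncate}
The functions $\hat w_\tau=\Pi w_\tau$ satisfy $T\hat w_\tau-\hat w_\tau=\tau\eta\,\Xi(d)+o(\eta)$.
\end{lemma}

\begin{proof}
By Proposition \ref{expansion} and the second part of \eqref{contract}, it suffices to show that $w_\tau-\hat w_\tau=o(\eta)$. Let $\Omega=\{w_\tau\notin Q\}$. Since $U$ has values in the interior of $Q$, \eqref{wclose} implies that $\inf_\Omega|d|\to\infty$ as $\eps\to0$. Hence $Tw_\tau-w_\tau=o(\eta)$ in $\Omega$.

Let $\varphi=(w_\tau-u_+)^+$, which vanishes outside $\Omega$. We claim that $g(w_\tau)\leq u_++B_d\varphi$ everywhere. Outside $\Omega$ this holds because $g(Q)\subset Q$. In $\Omega\cap\{d<0\}$ it holds because $g(w_\tau)=u_-+o(1)$. In $\Omega\cap\{d>0\}$ we have $w_\tau=\hat w_\tau+\varphi$, with $w_\tau$ and $\hat w_\tau$ close to $u_+$, and \eqref{perron} applies.

Consequently $\varphi\leq K*(B_d\varphi)+o(\eta)$, and Lemma \ref{tails} gives $\varphi=o(\eta)$. The function $(u_--w_\tau)^+$ is estimated in the same way.
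\end{proof}

For a constant $\delta>0$ we define
\[
 V=\Pi(\hat w_1-\delta\eta p_d),\qquad W=\Pi(\hat w_{-1}+\delta\eta p_d).
\]
Both functions obey the estimate \eqref{wclose}.

\begin{prop}\label{subsuper}
There is $\delta>0$ such that $V\leq TV$ and $TW\leq W$ for all small $\eps$.
\end{prop}

\begin{proof}
We treat $W$; the argument for $V$ is symmetric. Since $0\leq W-\hat w_{-1}\leq\delta\eta p_d$, \eqref{perron} gives
\[
 TW-T\hat w_{-1}\leq\delta\,K*(\eta B_dp_d)+C\delta\,K*(\eta1_{\{|d|\leq M\}}).
\]
By \eqref{moderate}, \eqref{contract} and (H1), there is $M'>M$, independent of $\eps$ and $\delta$, such that the right side is at most $(1-\sigma/2)\delta\eta p_d$ in $\{|d|>M'\}$. In $\{|d|\leq M'\}$ it is at most $C\delta\eta$, and we fix $\delta$ so small that this is at most $\frac12\eta\,\Xi(d)$. In both regions Lemma \ref{truncate} now gives $TW\leq\hat w_{-1}+\delta\eta p_d$ for small $\eps$. As $TW$ has values in $Q$, we conclude that $TW\leq W$.
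\end{proof}

\subsection{Ordering the barriers.}
We do not show that the barriers are monotone far from the interface. The following property is enough.

\begin{prop}\label{ordered}
For small $\eps$, we have $V(x-ae_9)\leq W(x)$ for all $x\in\R^9$ and $a\geq0$.
\end{prop}

\begin{proof}
We first work in the band $\mathcal B=\{|d|\leq2M\}$. There the $w_\tau$ have values in $Q$, and $\del_s\Phi>0$ for the relevant values of $s$. Since $h_1>h_0>h_{-1}$,
\[
 V\leq w_1\leq w_0\leq w_{-1}\leq W\quad\text{in }\mathcal B.
\]

Next we show that $\del_9w_0>0$ in $\mathcal B$. Let $\phi=\del_9d=\nu_9\circ\pi>0$. The Harnack and Schauder estimates give $|\nabla^j\nu_9|\leq C_j\ell^{-j}\nu_9$ on $\Gamma_\eps$. Differentiating $\pi=x-d\,\nabla d$, we find
\[
 \del_9\pi=e_9^\top+O(\phi/\ell),\qquad e_9^\top=e_9-\phi\,\nu.
\]
So the first eight components of $\del_9\pi$ are $O(\phi)$. The functions $h_0$ and $\ell^{-4}$ are restrictions of functions of $x'$ alone, with gradients $o(1)$. Their compositions with $\pi$ therefore have $x_9$-derivative $o(\phi)$. The same holds for $|A|^2\circ\pi$, because the Codazzi equations give
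\[
 \nabla_{e_9^\top}A=-\nabla^2\nu_9-\nu_9A^2=O(\ell^{-2}\nu_9).
\]
Hence $\del_9w_0=(U'(d)+o(1))\phi>0$ in $\mathcal B$.

Now let $V^a(x)=V(x-ae_9)$, $z=d(x)$ and $z'=d(x-ae_9)$. The function $d$ is non-decreasing in $x_9$, so $z'\leq z$. Suppose that $z'\leq M$ and $z\geq-M$. If both numbers lie in $[-2M,2M]$, the segment from $x-ae_9$ to $x$ lies in $\mathcal B$, and $V^a(x)\leq W(x)$ by what we have just proved. If $z>2M$, the same inequality follows from \eqref{wclose} and $U(M)<U(2M)$. If $z'<-2M$, it follows from $U(-2M)<U(-M)$.

Thus $\varphi=(V^a-W)^+$ vanishes unless $z'>M$ or $z<-M$. At the remaining points $|d|>M$, and $V^a$ and $W$ lie within $\sigma_1$ of the same state $u_\pm$. By (H2) and \eqref{perron}, $g(V^a)-g(W)\leq B_d\varphi$ everywhere. Proposition \ref{subsuper} then gives $\varphi\leq K*(B_d\varphi)$, and $\varphi=0$ by Lemma \ref{tails}.
\end{proof}

\section{The solutions. Monotonicity and level sets.}\label{solution}

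\subsection{Proof of Theorem \ref{main}.}
Let $u^0$ be the componentwise supremum of $V(\cdot-ae_9)$ over rational $a\geq0$. By Propositions \ref{subsuper} and \ref{ordered}, we have $V\leq u^0\leq W$ and $u^0\leq Tu^0$. Moreover $u^0(\cdot-ae_9)\leq u^0$ for rational $a\geq0$, and $T$ preserves this property. The iterates $T^ju^0$ therefore increase to a solution $u$ of \eqref{EQ} with $V\leq u\leq W$. This gives \eqref{close}. By Lemma \ref{regular} the solution is smooth, so it is non-decreasing in $x_9$.

The limit $\bar u$ of $u(\cdot+ae_9)$ as $a\to\infty$ solves \eqref{EQ}, and by \eqref{close} it lies within $\sigma_1$ of $u_+$. Hence
\[
 0\leq u_+-\bar u\leq K*\big(B_+(u_+-\bar u)\big),
\]
and iteration with \eqref{perron} gives $\bar u=u_+$. Likewise $u\to u_-$ as $x_9\to-\infty$. Lemma \ref{regular} now shows that $\del_9u>0$.

Each non-empty level set of a component of $u$ is thus an entire graph. By \eqref{close}, it lies within bounded distance of $\Gamma_\eps$. No affine graph does so, because $F$ grows cubically in a cone around the $X_1$-axis by \eqref{bdgg}. \qed

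\subsection{Proof of Theorem \ref{bernstein}.}
As before we may assume $n=9$, and we normalize $\int K=1$. For a measurable set $E$ put
\[
 v_E=K*(1_E-1_{E^c}),\qquad\Theta(E)=\{v_E>0\}.
\]
The map $\Theta$ preserves inclusions and commutes with translations. Define $h_\tau$ as in Section \ref{barriers}, with $c_4=0$. Let $E_\tau$ be the open region above the normal graph of $h_\tau$ over $\Gamma_\eps$, so that $E_1\subset E_0\subset E_{-1}$.

In this proof let $U=k*\operatorname{sgn}$, and fix $z_0>0$ with $U'>0$ on $[-z_0,z_0]$. Seen from any point of $\Gamma_\eps$, the sets $E$ with $E_1\subset E\subset E_{-1}$ converge locally to a half-space as $\eps\to0$, uniformly in the point and in $E$. Hence $v_E=U(d)+o(1)$ in $\R^9$, and $\nabla v_E=U'(d)\nabla d+o(1)$ in $\{|d|\leq z_0\}$. For each such $E$, the zero set of $v_E$ therefore lies in this band and crosses every normal segment once, transversally. So $\Theta(E)$ is the region above a smooth normal graph over $\Gamma_\eps$.

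Let $x\in\del E_\tau$ and write $\del E_\tau$ as the graph of $G$ over its tangent plane at $x$. With $L=\ell^{1/120}$, and for every $j$,
\[
 v_{E_\tau}(x)=-2\int_{|\xi'|<L}\int_0^{G(\xi')}K(\xi',t)\,dt\,d\xi'+O(\ell^{-j}).
\]
The inner integral is $K(\xi',0)G+\frac16\del_9^2K(\xi',0)G^3$, up to $|G|^5$ times a rapidly decaying function of $\xi'$. When we insert the Taylor expansion of $G$, the terms of weights $2$ and $4$ are odd in $\xi'$. Thus
\[
 v_{E_\tau}(x)=-c_KH+P^3+O(\ell^{-5}),\qquad c_K=\int K(\xi',0)\,\xi_1^2\,d\xi'>0,
\]
where $H=\Delta G(0)$ and $P^3$ is a curvature polynomial of weight $3$. On $\del E_\tau$ we have
\[
 H=\J_\eps h_\tau+O(\ell^{-3}\hh^2)=-\tau\eta+O(\ell^{-3}\hh^2),
\]
and $P^3=O(\vartheta\ell^{-3}+\ell^{-4}\hh)$ by Lemma \ref{cone}. By \eqref{small}, $v_{E_\tau}=(\tau c_K+o(1))\eta$ on $\del E_\tau$. Together with the previous paragraph, this shows that
\[
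 E_1\subset\Theta(E_1),\qquad\Theta(E_{-1})\subset E_{-1}.
\]

Let $E^0=\bigcup_{a\geq0}(E_1+ae_9)$. Since $E_0$ is an epigraph, $E_1\subset E^0\subset E_0$. Also $E^0\subset\Theta(E^0)$. The sets $\Theta^j(E^0)$ increase to an open set $E\subset E_{-1}$ with $E+ae_9\subset E$ for $a\geq0$, and monotone convergence gives $E=\Theta(E)$. So $\del E=\{v_E=0\}$ is a smooth connected hypersurface contained in $\{|d|\leq z_0\}$.

Let $\nu^E$ be its inner normal. Then $\nu^E_9\geq0$, and on $\del E$
\[
 |\nabla v_E(x)|\,\nu^E_9(x)=\del_9v_E(x)=2\int_{\del E}K(x-y)\,\nu^E_9(y)\,d\mathcal H^8(y).
\]
Since $K(0)>0$, the zero set of $\nu^E_9$ is open and closed. It is not all of $\del E$, because the band contains no vertical line. Hence $\nu^E_9>0$. Every vertical line passes from one side of the band to the other, so it meets $\del E$ exactly once. Thus $\del E$ is a smooth entire graph. It lies within bounded distance of $\Gamma_\eps$, so it is not affine. \qed

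\appendix

\section{Reduction of the models to \texorpdfstring{\eqref{EQ}}{(1.1)}}\label{appendix}

Here we prove Corollary \ref{models} by checking (H1)--(H4).

\subsection{Scalar equations.}
Let $m=1$ and $u_\pm=\pm1$, and assume (H1)--(H3). Suppose that
\begin{equation}\label{maxwell}
 \Lambda(s)=\int_{-1}^s(t-g(t))g'(t)\,dt\quad\text{satisfies}\quad\Lambda(1)=0,\quad\Lambda>0\text{ in }(-1,1).
\end{equation}
We claim that (H4) holds. The function $\Lambda\circ g^{-1}$ is a double-well potential on $[-1,1]$ with derivative $g^{-1}(v)-v$. We extend it to a $C^1$ function that is positive and grows quadratically outside this interval. Alberti and Bellettini \cite{AB} proved that, for such a potential and an even kernel $k\geq0$ with $\int(1+|z|)k<\infty$, the energy
\[
 \frac14\iint k(z-z')|v(z)-v(z')|^2\,dz\,dz'+\int\Lambda(g^{-1}(v))\,dz
\]
has a non-decreasing minimizer among functions with limits $\pm1$. The Euler--Lagrange equation is $k*v=g^{-1}(v)$ almost everywhere. So $U=k*v$ satisfies (H4).

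In case (b), let $g$ be the inverse of $s\mapsto s+\Pot'(s)$ on $[-1,1]$, extended smoothly. Then $g'>0$, $g'(\pm1)<1$ and $\Lambda\circ g^{-1}=\Pot$. If $v=K*g(v)$, then $u=g(v)$ solves (b) and has the same level sets as $v$.

In case (a), the operator $\mathcal A$ on the left generates an isotropic L\'evy process. Its transition laws are absolutely continuous. This is clear if $a>0$, and it follows from \cite[Theorem 27.7]{Sato} if the L\'evy measure has a density of infinite mass. Hence $\lambda(\lambda-\mathcal A)^{-1}$ is convolution with a radial probability density $K$, for each $\lambda>0$. The symbol of $\mathcal A$ is smooth and non-positive, so $\widehat K$ is smooth and $K$ has finite moments. Take $g(s)=s-\Pot'(s)/\lambda$, so that solutions of \eqref{EQ} solve (a). Then
\[
 \Lambda=\frac{\Pot}{\lambda}-\frac{(\Pot')^2}{2\lambda^2}.
\]
Since $(\Pot')^2\leq C\Pot$ on $[-1,1]$, conditions (H2), (H3) and \eqref{maxwell} hold for large $\lambda$.

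\subsection{Systems and the fourth order equation.}
Consider a system $D_i\Delta u_i+f_i(u)=0$ with $D_i>0$, $f$ smooth and $f(u_\pm)=0$. Suppose that $Df$ has non-negative off-diagonal entries in $Q$ and is irreducible in the interior, and that the eigenvalues of $Df(u_\pm)$ have negative real parts. Let $K_i$ be the kernel of $\lambda(\lambda-D_i\Delta)^{-1}$ and let $g(u)=u+f(u)/\lambda$. For large $\lambda$, (H1)--(H3) hold, and (H4) asks for a monotone standing front of the system.

The systems (d) and (e) have this form in the unknowns $(u,-v)$, with $Q=[0,1]\times[-1,0]$. For (d), a one-dimensional solution with monotone components joining $(u,v)=(0,1)$ to $(1,0)$ exists for every $\gamma>1$ \cite{ABCP, FSS}. For (e), these states are joined by a monotone travelling front whose speed is unique \cite{KanOn}. When $D=1$ and $a=b$, exchanging the two species reverses the speed, so the speed is zero.

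For (c), put $b=\beta/2$ and $v=u-\Delta u/b$. The equation is equivalent to
\[
 \Delta u+b(v-u)=0,\qquad\Delta v+b(u-v)+(u-u^3)/b=0,
\]
and we take $Q=[-1,1]^2$. The off-diagonal entries of $Df$ are $b$ and $(b^2+1-3u^2)/b$. Both are positive for $|u|<1$, since $b^2\geq2$. At $\pm(1,1)$ the matrix $Df$ has trace $-2b$ and determinant $2$.

For $\beta\geq\sqrt8$, the one-dimensional equation has an increasing solution $U_1$ from $-1$ to $1$; see \cite{PT} and \cite[Section 2]{BH}. The function $U_2=U_1-U_1''/b$ is the bounded solution of
\[
 U_2-U_2''/b=U_1+(U_1-U_1^3)/b^2.
\]
The right side increases from $-1$ to $1$, and therefore so does $U_2$. This verifies (H4) and completes the proof of Corollary \ref{models}. \qed

\end{document}
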